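# The Wulff crystal of bond percolation on ℤ² becomes round at a polynomial rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biskup, Louidor, Procaccia and Rosenthal conjectured that the isoperimetric limit shape of supercritical bond percolation on $\mathbb Z^2$ tends to a disk as $p\downarrow1/2$. Yao proved the analogue for site percolation on the triangular lattice, without a rate. We prove the original conjecture, with a polynomial rate. The proof transfers rotation invariance from critical to near-critical percolation and uses no scaling limit. It also shows that the subcritical correlation length on $\mathbb Z^2$ becomes isotropic.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$. Let $B(x,r)$ be the closed Euclidean disk, and put $B(r)=B(0,r)$. Let $\mathbb P_q$ be bond percolation on $\mathbb Z^2$ with parameter $q$.

For $p>1/2$, Biskup, Louidor, Procaccia and Rosenthal [BLPR] constructed a norm $\beta_p$, recalled in Section 7. Put
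$$W_p=\bigcap_{|u|=1}\{x:x\cdot u\le\beta_p(u)\},\qquad \widehat W_p=W_p/\sqrt{\operatorname{Leb}(W_p)}.$$
Let $\varphi_p$ be the least $\beta_p$-length of a Jordan curve enclosing unit area. They proved that the rescaled isoperimetric sets of the infinite cluster converge to $\widehat W_p$ up to translation. They also showed that $\varphi_p$ governs the isoperimetric profile and the modified Cheeger constant. In [BLPR, §1.3] they conjectured that $\widehat W_p$ tends to a disk as $p\downarrow1/2$.

**Previous results.** Write $L=L(p)$ for the characteristic length.

* For site percolation on the triangular lattice, Yao [Y1] proved that $\widehat W_p$ tends to a disk and that $L\varphi_p$ converges. The proof identifies $\beta_p$ with a first-passage time constant and applies [Y2]. Duminil-Copin [DC] proved asymptotic isotropy of the correlation length for the same model. These proofs use the near-critical scaling limit [GPS2] and give no rate.
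* On $\mathbb Z^2$, the time constant is known to be of order $1/L$ [CCD]. Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara [DKKMO] proved rotation invariance at the critical point. Convergence of the critical loops to CLE has been announced [OAI]; we do not use it.
* Manolescu and Mohanarangan [MM] proved isotropy for the self-dual random-cluster model as the cluster weight decreases to 4. They state isotropy of the correlation length as $p\uparrow p_c$ on $\mathbb Z^2$ as a conjecture, for cluster weights in $[1,4]$.

**New results.** Under $\mathbb P_{1-p}$, give open edges cost 0 and closed edges cost 1. Let $T$ be the passage time, and let $\mu_p(x)=\lim T(0,nx)/n$.

**Theorem 1.** For all $p>1/2$ we have $\beta_p=\mu_p$. There is $c>0$ such that, for all $p>1/2$ close enough to $1/2$, each of
$$\sup_{|u|=1}\left|\frac{\beta_p(u)}{\beta_p(1)}-1\right|,\qquad d_H\big(\widehat W_p,B(1/\sqrt\pi)\big),\qquad \left|\frac{\varphi_p}{2\sqrt\pi\,\mu_p(1)}-1\right|$$
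is at most $(p-1/2)^c$. Here $d_H$ is the Hausdorff distance.

The main step is a coupling that remains valid polynomially far beyond the scale $L$.

**Theorem 2.** There is $\alpha>0$ such that the following holds for all $p>1/2$ close enough to $1/2$ and all $\theta$. Percolations $\omega$ on $\mathbb Z^2$ and $\omega'$ on $e^{i\theta}\mathbb Z^2$, both with parameter $1-p$, can be coupled so that with probability at least $1-L^{-\alpha}$:

*whenever $u,v\in B(L^{1+\alpha})$ are connected in $\omega$, there are $u',v'$ connected in $\omega'$ with $|u-u'|,|v-v'|\le L^{1-\alpha}$.*

This also settles the Bernoulli case of the conjecture in [MM].

**Corollary 3.** Let $\chi(x)=\lim-\frac1n\log\mathbb P_{1-p}(0\leftrightarrow nx)$. Uniformly in unit vectors $u,v$, as $p\downarrow 1/2$,
$$\chi(u)/\chi(v)=1+O(\log\log L/\log L).$$

The exponents are not explicit. We do not claim that $L\varphi_p$ converges on $\mathbb Z^2$.

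**Method.** We show that lowering the parameter from $1/2$ to $1-p$ has the same large-scale effect as punching a Poisson family of mesoscopic round holes in critical percolation. The holes are rotation invariant, so the critical coupling of [DKKMO] applies.

The two-parameter interpolation is in the spirit of Aizenman and Grimmett [AG]. It rests on a loss of memory for four-arm events, an idea from [GPS1], which we prove here by a Doeblin–Harris argument. Recording clusters through their winding around punctures is an idea from [DKKMO].

## 2. Preliminaries

Throughout, $p$ is close to $1/2$, and $L$ is the least $n$ for which the $\mathbb P_{1-p}$-probability of crossing $[0,n]^2$ is below a small fixed constant. Constants $c,C>0$ may change from line to line and do not depend on $p$ or $\theta$. Radii of boxes are rounded to integers. A *dual path* crosses only closed edges.

Let $\Lambda_n=[-n,n]^2$, viewed also as a set of edges, and let $A(m,n)=\Lambda_n\setminus\Lambda_m$. The *wiring* of a box is the partition of its boundary vertices given by open connections inside it. A *crossing cluster* of $A(m,n)$ is a cluster of the configuration restricted to $A(m,n)$ that meets both boundaries. Let $\nu(m,n)$ be the number of crossing clusters.

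The event $\{\nu(m,n)\ge2\}$ is the alternating four-arm event, and it passes to sub-annuli. Only crossing clusters can be joined through $\Lambda_m$. Hence:

**(W)** If $\nu(m,n)\le1$, the wiring of $\Lambda_n$ does not depend on the edges of $\Lambda_m$. If $\nu(m,n)=2$, it depends on them only through the indicator that the two crossing clusters are joined.

Let $e_0$ be the edge from 0 to 1. Let $\Pi(n)$ be the event that its endpoints lie in distinct clusters of $\Lambda_n\setminus\{e_0\}$, both reaching $\partial\Lambda_n$. Put $\pi_q(n)=\mathbb P_q(\Pi(n))$, $\pi(n)=\pi_{1/2}(n)$ and $\pi(0)=1$. Call a product measure *admissible* if all its parameters lie in $[1-p,1/2]$.

We use the FKG, BK and Reimer inequalities and the following standard estimates; see [K], [N] (including §8.1 on other lattices), [KSZ] and [DMT]. Here $q\in[1-p,1/2]$ and $1\le m\le n\le L$.

* **(F1)** Admissible measures satisfy the RSW bounds, for open and dual paths, at scales $O(L)$. In particular an open or dual arm crosses $A(m,n)$ with probability at most $C(m/n)^c$. For $\mathbb P_{1/2}$ this holds at all scales.
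* **(F2)** We have $\pi_q(n)\asymp\pi(n)$. Under any admissible measure, $\mathbb P(\Pi(n))\le C\pi(n)$ and $\mathbb P(\nu(m,n)\ge2)\le C\pi(n)/\pi(m)$. Also $\pi(n)/\pi(m)\ge c(m/n)^{2-c}$ and $(p-\frac12)L^2\pi(L)\asymp1$.
* **(F3)** Under $\mathbb P_q$, three alternating arms from radius $m$ to $n$ in a half-plane have probability at most $C(m/n)^2$. Six vertex-disjoint arms in the plane, of types open, dual, dual, open, dual, dual, have probability at most $C(m/n)^{2+c}$.
* **(F4)** For all $k$, $\mathbb P_{1-p}(0\leftrightarrow\partial\Lambda_k)\le Ce^{-ck/L}$. Moreover $\chi$ is a norm and $\chi(x)\asymp|x|/L$.

From (F2), $\pi(2n)\asymp\pi(n)$, and
$$\sum_{k\le n}k\pi(k)\le Cn^2\pi(n),\qquad (p-\tfrac12)n^2\pi(n)\le C(n/L)^c,\qquad L\ge c(p-\tfrac12)^{-1/2}.\tag{1}$$

We need a variant of the six-arm bound. Two clusters are *adjacent* if some edge has an endpoint in each.

**Lemma 4.** Let $E(m,n)$ be the event that $A(m,n)$ has two crossing clusters that are not adjacent within $A(m,n)$. Then $\mathbb P_q(E(m,n))\le C(m/n)^{2+c}$.

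*Proof.* The event passes to sub-annuli. By independence, it suffices to prove $\mathbb P_q(E(m,Km))\le CK^{-2-c}$ for each large $K$ and all $m\ge m_0(K)$, with $c,C$ independent of $K$.

Take two such clusters $\mathcal C,\mathcal C'$. Call a face a *contact* if it has a corner in each. Suppose that both clusters cross an annulus containing no contact. Then they and the dual paths along their boundaries give the six arms of (F3). So, except with probability $CK^{-2-c}$, there is a contact $f$ in $A(2m,Km/2)$.

Suppose first that at least $k$ contacts lie within distance $m/2$ of $f$. At each of them the clusters occupy opposite corners, and a third corner $w$ belongs to neither. Open one edge from $w$ to $\mathcal C$ and close the other edges at $w$. Now $w$ is the only vertex of one crossing cluster that is adjacent to a certain other crossing cluster. Any configuration has at most $\nu(m,Km)^2$ vertices with this property, and $\mathbb E\,\nu(m,Km)^2\le C$ by BK. Only four edges were changed, so summing over $w$ bounds the probability of this case by $C/k$. Take $k=K^3$.

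Suppose next that fewer than $k$ contacts lie within distance $m/2$ of $f$. Fix $\frac1{10}=\delta_0\gg\delta_1\gg\dots\gg\delta_k$. One of the annuli around $f$ with radii $\delta_jm,\delta_{j-1}m$ contains no contact. By a union bound, this has probability at most $CK^2\sum_j\delta_j^{-2}(\delta_j/\delta_{j-1})^{2+c}$. A suitable choice of the $\delta_j$ makes this at most $K^{-3}$. ∎

## 3. Loss of memory

Fix $q\in[1-p,1/2]$ and work under $\mathbb P_q$. Let $\mathcal M_n$ be the cone of increasing functions of the configuration in $\Lambda_n$ that depend only on its wiring. Let $P_m$ be conditional expectation given the edges of $\Lambda_m$. It maps $\mathcal M_n$ to $\mathcal M_m$. Put
$$\operatorname{osc}g=\max g-\min g,\qquad V_n(g)=\pi_q(n)\operatorname{osc}g,\qquad I(g)=\mathbb E[g(\omega\cup e_0)-g(\omega\setminus e_0)].$$
Fix $C_0$ with $\mathbb P_q(\nu(m,n)\ge2)\le C_0\pi_q(n)/\pi_q(m)$. By (W), for $g\in\mathcal M_n$,
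$$I(P_mg)=I(g),\qquad 0\le I(g)\le V_n(g),\qquad V_m(P_mg)\le C_0V_n(g).\tag{2}$$

**Proposition 5.** If $m\ge C$ and $Cm\le n\le L/C$, there is $H\in\mathcal M_m$ with $I(H)\ge c$ and $V_m(H)\le C$ such that
$$V_m\big(P_mg-I(g)H\big)\le C(m/n)^cV_n(g)\qquad\text{for all }g\in\mathcal M_n.$$

We first prove a conditional form of Kesten's arm gluing.

**Lemma 6.** For each $\varepsilon>0$ there are $\delta,k_0>0$ with the following property. Let $k\ge k_0$, $m\le k/2$ and $4k\le n\le L$. Put $A^-=A(m,k)$ and $A^+=A(2k,n)$, and let $\nu^\pm$ count their crossing clusters. There are events $G^\pm\subset\{\nu^\pm=2\}$, determined by $A^\pm$, such that $\mathbb P(\{\nu^\pm=2\}\setminus G^\pm)\le\varepsilon$ and
$$\mathbb P\big(\nu(m,n)\ge2\ \big|\ \omega|_{A^-\cup A^+}\big)\ge\delta\qquad\text{on }G^-\cap G^+.$$

*Proof.* Measure lengths in units of $k$. We use the following fact.

**(H)** Fix a lattice segment of length at most 4, one side of it, and radii $u<u'\le1/10$. Consider all square half-annuli on that side, with these radii, centred on the segment. Except with probability $Cu^{-1}(u/u')^2$, every open or dual path crossing one of them is joined inside it to its flat side, by a path of the same type.

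Indeed, a crossing that is not so joined is flanked by two arms of the other type. Now use (F3) and a union bound over $O(1/u)$ positions.

We construct $G^+$. The construction of $G^-$ is the same with inside and outside exchanged. Choose $1\gg u_4\gg u_3\gg u_2\gg u_1\gg v'\gg v$, in this order, so that the events discarded below have total probability at most $\varepsilon$.

Let $S$ be the inner boundary of $A^+$. Using (F1), discard the event that an open or dual crossing cluster of $A^+$ comes within $2u_4$ of a corner of $S$. On the rest of $S$, require (H) on the side of $A^+$ for the radii $(u_1,u_2)$, $(2u_2,u_3)$ and $(2u_3,u_4)$. Every open or dual crossing cluster then reaches $S$ at four points with mutual distances at least $u_1$.

If $\nu^+=2$, take the two open crossing clusters and two dual ones separating them. Choose greedily one of these points $y_i$ for each of the four clusters, with mutual distances at least $u_1/3$. This is possible because each earlier choice excludes at most one candidate. By planarity, the types of $y_1,\dots,y_4$ alternate around $S$.

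Let $S'$ be the concentric square at distance $v$ inside $S$. Consider (H) on the outer side of $S'$, with radii $(2v,v')$. Using Markov's inequality, discard those configurations of $A^+$ given which it fails with probability more than $1/2$. This defines $G^+$.

Let $R_i^+$ be the $2v'\times v$ rectangle between $S$ and $S'$ at $y_i$. Given a configuration in $G^+$, the $i$th cluster is joined across $R_i^+$ to $S'$ with conditional probability at least $1/2$. This is a monotone event of the edges of $R_i^+$. When it occurs, every lengthwise crossing of $R_i^+$ of the same type is joined to the cluster.

Join the four rectangles $R_i^+$ to the four rectangles $R_i^-$, matching types and cyclic order, by disjoint corridors in $A(k,2k)$. Each corridor is a chain of rectangles whose number and aspect ratios are bounded in terms of $\varepsilon$. By RSW and FKG, each corridor joins its two clusters with probability bounded below. The four events are conditionally independent, and together they give four alternating arms across $A(m,n)$. ∎

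**Lemma 7.** For each $\varepsilon>0$ there are $K_\varepsilon,C_\varepsilon$ with the following property. For $C_\varepsilon\le m\le L/K_\varepsilon$ there is $h_m\in\mathcal M_m$ with $I(h_m)=1$ and $V_m(h_m)\le2C_0$. For every $n\in[K_\varepsilon m,L]$ and $g\in\mathcal M_n$, there is $t\in[0,I(g)]$ with
$$P_mg-th_m\in\mathcal M_m,\qquad V_m(P_mg)\le\varepsilon V_n(g)+C_\varepsilon t.$$

*Proof.* Let $\varepsilon'\le1/4$ be small. By Reimer's inequality, (F1) and (F2), we can fix $M$ with
$$\mathbb P(\nu(j,Mj)\ge3)\le\varepsilon'\pi_q(Mj)/\pi_q(j)\qquad(Mj\le L).$$
Put $k=Mm$ and $K_\varepsilon=2M^2$. By (2), at the cost of a factor $C_0$, we may assume $n=K_\varepsilon m$. Apply Lemma 6 with an error so small that
$$\mathbb P(\{\nu^-\ge2\}\setminus G^-)\le2\varepsilon'\frac{\pi_q(k)}{\pi_q(m)},\qquad \mathbb P(\{\nu^+\ge2\}\setminus G^+)\le2\varepsilon'\frac{\pi_q(n)}{\pi_q(2k)}.\tag{3}$$

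On $\{\nu^\pm=2\}$, let $J^\pm$ indicate that the two crossing clusters of $A^\pm$ are joined through its inner box. Put $h=P_m(\mathbf 1_{G^-}J^-)$. Then $h\in\mathcal M_m$ and $V_m(h)\le C_0\pi_q(k)$.

On $\Pi(k)\cap G^-$ the edge $e_0$ is pivotal for $J^-$. Since $\Pi(k)\subset\Pi(m)\cap\{\nu^-\ge2\}$, independence and (3) give $I(h)\ge\pi_q(k)/2$. Set $h_m=h/I(h)$.

Let $w=w(\omega|_{A^+})\ge0$ be the change in $g$ when $\Lambda_{2k}$ goes from all closed to all open. By (W), on $G^+$ we have $g=g_0+wJ^+$, with $g_0$ determined by $A^+$.

On $G^-\cap G^+\cap\{\nu(m,n)\ge2\}$ we claim that $J^+=J^-$ for every configuration of $\Lambda_m$. Each of the two crossing clusters of $A(m,n)$ contains one crossing cluster of $A^-$ and one of $A^+$. So $J^-=1$ implies $J^+=1$. If $J^-=0$, the wiring of $\Lambda_k$ is the same as when $\Lambda_m$ is all closed, so $J^+=0$. This proves the claim.

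Hence, for configurations $\xi\le\xi'$ of $\Lambda_m$, monotonicity of $g$ and Lemma 6 give
$$P_mg(\xi')-P_mg(\xi)\ge\delta\,\mathbb E[w\mathbf 1_{G^+}]\,\big(h(\xi')-h(\xi)\big).$$
So $P_mg-th_m\in\mathcal M_m$ for $t=\delta\,\mathbb E[w\mathbf 1_{G^+}]I(h)$. Applying $I$ shows $t\le I(g)$. Finally, by (2) and (3),
$$V_m(P_mg)\le C_0V_{2k}(P_{2k}g)=C_0\pi_q(2k)\,\mathbb Ew\le 2C_0t/\delta+2\varepsilon'C_0V_n(g).\qquad∎$$

*Proof of Proposition 5.* Apply Lemma 7 twice with $\varepsilon=1/2$. This gives $C_1\ge\max(1,2C_0)$ such that
$$V_m(P_mg)\le\tfrac14V_n(g)+C_1I(g)$$
whenever $m$ and $n/m$ are large. Call $g\in\mathcal M_n$ *regular* if $V_n(g)\le4C_1I(g)$. For regular $g$ we get $V_m(P_mg)\le2C_1I(g)$.

Now apply Lemma 7 with $\varepsilon=1/(8C_1)$. For regular $g$,
$$I(g)\le V_m(P_mg)\le\tfrac12I(g)+C_\varepsilon t.$$
So $t\ge\gamma I(g)$ for a constant $\gamma\in(0,1/2]$. Thus there is a constant $K$ such that, if $n\ge Km$, then
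$$g'=P_mg-\gamma I(g)h_m\in\mathcal M_m,\qquad I(g')=(1-\gamma)I(g).$$
Oscillation is additive on increasing functions, so $V_m(g')\le V_m(P_mg)\le4C_1I(g')$. Hence $g'$ is again regular.

Let $k$ be maximal with $K^km\le n$, and iterate along the scales $m_j=K^{k-j}m$. For regular $g$ we obtain $P_mg=I(g)H+g_k$, where
$$H=\sum_{j=1}^k\gamma(1-\gamma)^{j-1}P_mh_{m_j},\qquad V_m(g_k)\le4C_1(1-\gamma)^kI(g).$$
Here $H$ does not depend on $g$, and $I(H)\ge\gamma$ and $V_m(H)\le2C_0^2$.

A general $g\in\mathcal M_n$ is the difference of the regular functions $g+V_n(g)h_n$ and $V_n(g)h_n$. Both have $I\le2V_n(g)$, so the result follows by linearity. ∎

## 4. Trading the parameter for holes

Fix a small constant $c_*$, and suppose that
$$\sqrt L\le r,\qquad \sqrt{rL}\le\rho\le c_*L,\qquad N\ge L.$$
Let $Z$ be the intersection of $B(2N)$ with a square grid of mesh $\rho$, of any orientation, that avoids the lattice edges. Its points are called *punctures*. An event is *$Z$-topological* if, for every lattice box containing no puncture, it depends on the edges of that box only through the wiring.

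Let the *window* $\mathcal W$ be $\Lambda_{10N}$ or $\Lambda_{20N}$. For an edge $e$, let $Q_e$ be the square with diagonal $e$. These squares tile the plane. Define a measure $\mathbf P_{q,s}$ as follows.

1. Take a Poisson process $\mathcal X$ of intensity $s$ on $\bigcup_{e\in\mathcal W}Q_e$. An edge is *buffered* if it meets $B(x,3r)$ for some $x\in\mathcal X$.
2. Using independent uniform labels, sample a configuration $\xi$ with parameter $q$ on the unbuffered edges of $\mathcal W$ and parameter $1/2$ on all other edges.
3. For $S\subset\mathcal X$, obtain $\xi_S$ from $\xi$ by closing all edges that meet $\bigcup_{x\in S}B(x,r)$. The final configuration is $\xi_{\mathcal X}$.

Thus $\mathbf P_{1-p,0}$ agrees with $\mathbb P_{1-p}$ in the window, while $\mathbf P_{1/2,s}$ is critical percolation with independent round holes.

**Proposition 8.** There are numbers $s_r\ge0$, depending only on $p$ and $r$, with the following properties. Put $\bar s=C_*(p-\frac12)\pi(r)$ for a suitable constant $C_*$. Then $s_{r'}\le\bar s$ for $r'\in[r/2,2r]$. For every increasing $Z$-topological event $\mathcal U$,
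$$|\mathbf P_{1-p,0}(\mathcal U)-\mathbf P_{1/2,s_r}(\mathcal U)|\le C(N/\rho)^2(r/L)^c,\tag{4}$$
$$|\partial_s\mathbf P_{1/2,s}(\mathcal U)|\le C(N/\rho)^2/\bar s\qquad(0\le s\le\bar s).\tag{5}$$

Put $R=r(L/r)^{c'}$, where $c'\le1/8$ is one eighth of the exponent in the middle bound of (1). For small $c_*$ we have $Cr\le R\le\rho/4$.

For $x\in Q_{e_0}$, let $\mathbb E^x$ be expectation with parameter $1/2$ on the edges meeting $B(x,3r)$ and parameter $q$ elsewhere. Let $\omega^x$ be $\omega$ with the edges meeting $B(x,r)$ closed. The effect of one hole is measured by
$$\Delta(g)=\int_{Q_{e_0}}\big(\mathbb E_qg(\omega)-\mathbb E^xg(\omega^x)\big)\,dx.$$

**Lemma 9.** There is a piecewise constant function $\kappa(q)\asymp1/\pi(r)$ on $[1-p,1/2]$ such that
$$|I(g)-\Delta(g)/\kappa(q)|\le C(r/R)^c\,\pi(R)\operatorname{osc}g\qquad\text{for all }g\in\mathcal M_R.$$

*Proof.* Apply Proposition 5 with $m=10r$ and $n=R$, and set $\kappa=\Delta(H)$. We have $\Delta(g)=\Delta(P_mg)$, and $|\Delta(f)|\le\operatorname{osc}f$ for every $f$. So $\kappa\le C/\pi(r)$, and the estimate follows once we show $\kappa\ge c/\pi(r)$.

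Write $H^j$ and $H_j$ for $H$ evaluated with $\Lambda_j$ all open and all closed, respectively. For any admissible measure and $2j\le m$,
$$\mathbb E[H-H_{2j}]\ge c\,\mathbb E[H^j-H_j],\qquad \mathbb E[H^{2j}-H]\ge c\,\mathbb E[H^j-H_j].\tag{6}$$
Indeed, let $O$ be the event that an open circuit in $A(j,2j)$ surrounds $\Lambda_j$. By (W), $H=H^j$ on $O$. Thus $H-H_{2j}\ge\mathbf 1_O(H^j-H_{2j})$. Condition on the edges outside $\Lambda_{2j}$ and use FKG and RSW to get the first bound. A dual circuit gives the second.

By Russo's formula, (F2) and (1),
$$0\le\zeta:=\mathbb E^xH-\mathbb E_qH\le C(p-\tfrac12)r^2\pi(r)\operatorname{osc}H\le C(r/L)^c/\pi(r).$$
Take $j=\lfloor r/8\rfloor$, so that $\Lambda_{4j}\subset B(x,r)$. Monotonicity and (6) give
$$\begin{aligned}\mathbb E_qH-\mathbb E^xH(\omega^x)&\ge\mathbb E^x[H-H_{4j}]-\zeta\ \ge\ c\,\mathbb E^x[H^{2j}-H]-\zeta\\&\ge c\,\mathbb E_q[H^{2j}-H]-2\zeta\ \ge\ c^2\,\mathbb E_q[H^j-H_j]-2\zeta.\end{aligned}$$
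By (2), $\mathbb E_q[H^j-H_j]\ge I(H)/\pi_q(j)\ge c/\pi(r)$. Since $r/L\le c_*^2$, the lower bound on $\kappa$ follows.

Finally, $I(g)$ and $\Delta(g)$ are continuous in $q$, uniformly over $\operatorname{osc}g\le1$. So $\kappa$ can be made piecewise constant at the cost of doubling $C$. ∎

The next lemma is modelled on the stability argument of [GPS2, §8]. Let $\mathcal N(v;m,n)$ be the event that, for some $S\subset\mathcal X$, the configuration $\xi_S$ has at least two crossing clusters in $v+A(m,n)$. It depends only on the labels in that annulus and the Poisson points within $4r$ of it.

**Lemma 10.** If $q\in[1-p,1/2]$, $s\le\bar s$ and $10r\le m\le n\le\rho$, then
$$\mathbf P_{q,s}(\mathcal N(v;m,n))\le K\pi(n)/\pi(m)$$
for a constant $K$.

*Proof.* We use induction on $n-m$, for all $v$ at once. For $n\le200m$ the bound holds if $K$ is large. Otherwise write $v=0$ for simplicity. Start from a set $S$ realizing the event, and remove one at a time its points $x$ with $8m\le\|x\|_\infty\le n/8$.

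If two crossing clusters remain at the end, then $\xi$ has two crossing clusters in $A(9m,n/9)$. Given $\mathcal X$, the law of $\xi$ is admissible. So this has probability at most $C\pi(n)/\pi(m)$.

Otherwise, removing some $x$ lowers the number of crossing clusters below two. Let $y$ be the vertex nearest to $x$, and let $t=\|y\|_\infty$. The removal changes the wiring of $y+\Lambda_{t/4}$. By (W), all three events
$$\mathcal N(0;m,t/2),\qquad\mathcal N(y;10r,t/4),\qquad\mathcal N(0;2t,n)$$
occur. They are independent and do not depend on the point $x$. By the Mecke formula, the induction hypothesis and (1), this case has probability at most
$$CK^3s\sum_{t\le n}t\,\frac{\pi(t)}{\pi(r)}\cdot\frac{\pi(n)}{\pi(m)}\le CK^3C_*(\rho/L)^c\,\frac{\pi(n)}{\pi(m)}.$$
Choosing $K$ large and then $c_*$ small closes the induction. ∎

*Proof of Proposition 8.* Put $F(q,s)=\mathbf P_{q,s}(\mathcal U)$. Russo's formula and its Poisson analogue give
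$$\partial_qF=\sum_{e\in\mathcal W}I_e,\qquad-\partial_sF=\sum_{e\in\mathcal W}\Delta_e.$$
Here $I_e$ is the probability that $e$ is unbuffered and pivotal. The term $\Delta_e$ is the integral over $x\in Q_e$ of the expected decrease in $\mathbf 1_{\mathcal U}$ caused by adding $x$ to $\mathcal X$.

Define
$$s(q)=\int_{1-p}^q\frac{dt}{\kappa(t)},\qquad s_r=s(1/2).$$
Then $s_r\le C(p-\frac12)\pi(r)$, which determines $C_*$. Except at finitely many $q$,
$$\frac d{dq}F(q,s(q))=\sum_{e\in\mathcal W}(I_e-\Delta_e/\kappa).\tag{7}$$

For each $e$, fix a lattice symmetry taking $e_0$ to $e$, and let $v_e$ be the image of 0. Let $d_e$ be the largest integer $d\le\rho$ such that $v_e+\Lambda_d$ contains no puncture. By (1),
$$(p-\tfrac12)\sum_e\pi(d_e)\le C(N/\rho)^2,\qquad (p-\tfrac12)\sum_{e:\,d_e<4R}\pi(d_e)\le C(N/\rho)^2(R/L)^c.\tag{8}$$

*A bound for every edge.* If $e$ is unbuffered, no hole meets $v_e+\Lambda_r$. If it is also pivotal, then $\xi$ has four arms from $e$ to distance $\min(r,d_e)$. Given $\mathcal X$, this has probability at most $C\pi(\min(r,d_e))$. When $d_e>20r$, changing $e$ or adding a point of $Q_e$ can affect $\mathcal U$ only if $\mathcal N(v_e;20r,d_e)$ occurs. That event does not depend on the labels in $v_e+\Lambda_r$. So Lemma 10 gives, for all $s\le\bar s$,
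$$I_e\le C\pi(d_e),\qquad|\Delta_e|\le C\pi(d_e)/\pi(r).\tag{9}$$
(For $d_e\le20r$ the second bound is trivial.) Together with (8), this proves (5).

*Cancellation for most edges.* Suppose that $d_e\ge4R$ and $v_e+\Lambda_R\subset\mathcal W$. Both $I_e$ and $\Delta_e$ receive contributions only from the event $\mathcal N(v_e;3R,d_e)$. It has probability at most $C\pi(d_e)/\pi(R)$ and is independent of the Poisson points in $v_e+\Lambda_{2R}$.

The probability that $v_e+\Lambda_{2R}$ contains a Poisson point is at most $CsR^2$. As in the proof of (9), this case contributes at most $CsR^2\pi(r)\pi(d_e)/\pi(R)$ to each of $I_e$ and $|\Delta_e|/\kappa$.

If there is no such point, condition on $\mathcal X$ and on the labels outside $v_e+\Lambda_R$. Inside this box the law is $\mathbb P_q$. After applying the lattice symmetry, $\mathbf 1_{\mathcal U}$ becomes a function $g\in\mathcal M_R$. The two conditional contributions are exactly $I(g)$ and $\Delta(g)$, so Lemma 9 applies.

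We have $sr^2\le C(r/L)^c$ and $\pi(r)/\pi(R)\le C(R/r)^2$. Therefore
$$|I_e-\Delta_e/\kappa|\le C\pi(d_e)\big[(r/R)^c+(R/r)^4(r/L)^c\big].$$

*Summation.* Use (9) for the edges with $d_e<4R$. Use it also for the $O(NR)$ edges within $R$ of the boundary of the window, for which $d_e=\lfloor\rho\rfloor$. Integrating (7) and using (8), we bound the left side of (4) by
$$C(N/\rho)^2\big[(r/R)^c+(R/r)^4(r/L)^c+(R/L)^c+R/N\big].$$
By the choice of $R$, this proves (4). ∎

## 5. Proof of Theorem 2

**Lemma 11.** Let $q\in[1-p,1/2]$ and $100\le a\le b\le L\le N$. Fix a square grid of mesh $a$. Except with $\mathbb P_q$-probability $CN^2e^{-cb/a}$, every vertex $v\in B(N)$ whose cluster has diameter at least $b$ has an *anchor* $(z,O)$, meaning that:

* $z$ is a grid point, and $O\subset B(z,2a)\setminus B(z,a)$ is an open circuit surrounding $z$;
* $O\subset B(v,b)$, and $O$ is joined to $v$ by an open path in $B(v,b)$.

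*Proof.* We may assume that $b/a$ is large. Put $k=\lfloor b/10\rfloor$. Within $B(v,b/2)$, the vertex $v$ is joined to a short-way open crossing of a $k\times3k$ rectangle with corners in $k\mathbb Z^2$.

Consider one such rectangle, say $[0,k]\times[0,3k]$. Let $\Gamma_1,\Gamma_2,\dots$ be its successive lowest vertex-disjoint open left-right crossings. Every open left-right crossing meets one of them. Given $\Gamma_1,\dots,\Gamma_i$, the edges of the strip $[0,k]\times\mathbb R$ above $\Gamma_i$ are unconditioned.

Choose $ck/a$ abscissae $x_j$, at distance at least $200a$ from one another and from $0$ and $k$. Let $y_j$ be a highest point of $\Gamma_i$ with abscissa within $10a$ of $x_j$. Let $z_j$ be a grid point within $a$ of $(x_j,\operatorname{Im}y_j+10a)$. Then $B(z_j,2a)$ lies above $\Gamma_i$.

Resample all edges not above $\Gamma_i$. With probability at least $c$, independently in $j$, the resampled configuration has open circuits around $z_j$ at radii in $(a,2a)$ and in $(25a,50a)$, joined inside $B(z_j,50a)$. The larger circuit surrounds $y_j$, so it meets $\Gamma_i$. Follow the connection from the smaller circuit until it first meets $\Gamma_i$. This uses no resampled edge.

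So $\Gamma_i$ is joined to a suitable circuit except with probability $e^{-cb/a}$. Sum over the rectangles and over $i\le3k+1$. ∎

Draw the interfaces between open and dual clusters as disjoint simple polygonal *loops*. The components of their complement are thin neighbourhoods of the clusters. A loop has *open* or *dual type* according to the cluster whose exterior boundary it is.

The following is [DKKMO, Theorem 1.2], for cluster weight 1 and mesh $1/L$, written in lattice units.

**Critical rotation invariance.** There is $c_0>0$ such that, for all large $L$ and all $\theta$, critical percolations $\omega$ on $\mathbb Z^2$ and $\omega'$ on $e^{i\theta}\mathbb Z^2$ can be coupled as follows. With probability at least $1-L^{-c_0}$, every loop of either configuration contained in $B(L^{1+c_0})$ has a *partner* in the other. A partner is a loop of the same type that is within uniform distance $\sigma=L^{1-c_0}$ after reparametrization.

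We convert this into a statement about paths.

**Lemma 12.** There is $c_1\in(0,1/2)$ such that, with $\eta=L^{1-c_1}$, the following holds in this coupling with probability at least $1-L^{-c_1}$. To each $v\in B(L^{1+c_1})$ whose $\omega$-cluster has diameter at least $\eta$, one can assign a vertex $\phi(v)$ of $e^{i\theta}\mathbb Z^2$. For every $\omega$-open edge $uv$ between such vertices, $\phi(u)$ and $\phi(v)$ are joined by an $\omega'$-open path in $B(v,\eta)$.

*Proof.* We may assume $c_0<1$. Put $a=10\sigma$ and $b=L^{1-c_0/2}$, and take $c_1<c_0/2$ small. By Lemma 11, we may assume that anchors exist in $B(L^{1+c_0})$ for both configurations. By (F1), we may assume that no open or dual path joins $B(2L^{1+c_0/2})$ to the outside of $B(L^{1+c_0}/2)$. Then every loop whose partner is used below has one.

Call an $\omega'$-loop *small* if its diameter is at most $5a$, and *large* otherwise. Let $(z_v,O_v)$ be an anchor of $v$. The partner of a large loop has diameter greater than $4a$, so it can neither cross $O_v$ nor lie inside it. Hence large loops avoid $B(z_v,a-\sigma)$.

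Let $\psi(v)$ be a point just outside the outermost small loop surrounding $z_v$. If there is no such loop, put $\psi(v)=z_v$; a generic choice of the grid keeps $z_v$ off the loops. No small loop surrounds $\psi(v)$. Moreover $\psi(v)$ is joined to $z_v$ in $B(z_v,6a)$ by a curve that meets no large loop.

*Step 1: for an open edge $uv$, the points $\psi(u)$ and $\psi(v)$ are joined in $B(v,3b)$ by a curve avoiding all $\omega'$-loops.*

Suppose not, and let $U$ be a disk about $v$ of generic radius slightly less than $3b$. The loops cut $U$ along finitely many disjoint crosscuts and closed curves. So a single one of these, $\lambda'$, separates the two points in $U$.

This piece does not belong to a small loop: a small closed curve surrounds neither point, and a small crosscut misses $B(v,2b)$. Hence $\lambda'$ belongs to a large loop and separates $z_u$ from $z_v$ in $U$.

If $\lambda'$ is a crosscut, close it with an arc of $\partial U$. Close the corresponding piece of the partner loop with the same arc and two segments of length at most $\sigma$. Straight-line homotopy shows that the resulting curve has different winding numbers about $z_u$ and $z_v$. But it is disjoint from the connected set formed by $O_u$, $O_v$, their interiors and the open connection between them. This is a contradiction.

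*Step 2: the component containing $\psi(v)$ is that of an open cluster.*

Let $\ell$ be the exterior boundary of the cluster of $v$, and let $\ell'$ be its partner. Then $\ell'$ is large, has open type, and surrounds $z_v$ and $\psi(v)$. Let $\lambda'$ be the innermost $\omega'$-loop surrounding $\psi(v)$. It is large and surrounds $z_v$. We show that $\lambda'=\ell'$.

Suppose that $\lambda'$ is strictly inside $\ell'$. Take an anchor $(w,O')$ in the open cluster whose exterior boundary is $\ell'$. The loop $\lambda'$ cannot surround $O'$, cross it, or lie inside it. So $\lambda'$ neither meets nor surrounds $B(w,a)$, whereas $\ell'$ surrounds this disk.

It follows that the partner $\lambda$ of $\lambda'$ surrounds $z_v$ but not $w$, while $\ell$ surrounds both. But $\lambda$ must surround $O_v$, and hence the whole cluster of $v$. So $\lambda$ equals or surrounds $\ell$, a contradiction.

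Now let $\phi(v)$ be the vertex of this open cluster nearest to $\psi(v)$. The curve of Step 1 can be replaced by an open path within distance 2 of it, and $4b\le\eta$. ∎

*Proof of Theorem 2.* Let $\alpha$ be small compared with $c_1$. Put $N=L^{1+\alpha}$ and $\rho=L^{1-2\alpha}$. Take the punctures $Z$ from a translate of $\rho\mathbb Z^2$ that avoids the edges of both lattices.

If $z,z+3\rho\in Z$, say that an open cluster *marks* $z$ if it contains a closed walk with different winding numbers about $z$ and $z+3\rho$. Such a cluster meets the segment $[z,z+3\rho]$. Let $\mathcal A$ be the set of pairs $(z,z')$ with $|z-z'|\ge10\rho$ that are marked by a common cluster.

The set $\mathcal A$ is increasing in the configuration. Rerouting walks inside a box without punctures does not change their winding numbers. So for any increasing family $\mathcal V$ of sets of pairs, the event $\mathcal U=\{\mathcal A\in\mathcal V\}$ is increasing and $Z$-topological, on either lattice.

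Below, $\lesssim$ denotes inequality up to an additive error $CL^{C\alpha-c}$, with $c,C$ independent of $\alpha$ and $\mathcal V$.

Put $r_0=L^{1-c_1/2}$. The differences $s_{r_0+j\eta}-s_{r_0+(j+1)\eta}$ telescope. Hence there is $r\in[r_0,2r_0-\eta]$ with
$$s_r\le s_{r+\eta}+C\bar s\,\eta/r_0.\tag{10}$$
Let $\mathbf P$ be the model of Section 4 on $\mathbb Z^2$, with hole radius $r+\eta$ and window $\Lambda_{20N}$. Let $\mathbf P'$ be the model on $e^{i\theta}\mathbb Z^2$, with hole radius $r$ and window $e^{i\theta}\Lambda_{10N}$. Write $\mathbb P'_{1-p}$ for percolation on the rotated lattice. We claim that
$$\mathbb P_{1-p}(\mathcal U)\lesssim\mathbf P_{1/2,s_{r+\eta}}(\mathcal U)\lesssim\mathbf P_{1/2,s_r}(\mathcal U)\lesssim\mathbf P'_{1/2,s_r}(\mathcal U)\lesssim\mathbb P'_{1-p}(\mathcal U).\tag{11}$$

The first and last steps follow from (4). Here we also use (F4): at parameter $1-p$, the clusters meeting $B(2N)$ stay in the window except with probability $CN^2e^{-cN/L}$. The second step follows from (5), (10) and monotonicity in $s$.

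For the third step, use the coupling of Lemma 12 and a single independent Poisson process for both sets of holes. The second window lies inside the first. By (F1), up to an error
$$C(N/L^{1+c_1})^c+C(N/\rho)^2(\eta/\rho)^c,$$
every critical cluster of diameter at least $\rho$ that meets $B(2N)$ lies in $B(L^{1+c_1})$ and stays at distance more than $3\eta$ from $Z$.

Take the walks witnessing a pair of $\mathcal A$ in the first model, together with a path joining them. Replace each edge by the path given by Lemma 12. The old walks avoid the holes of radius $r+\eta$, so the new walks avoid the holes of radius $r$. Their winding numbers about the punctures are unchanged. So the pair also belongs to $\mathcal A$ in the second model. This proves (11).

Since (11) holds for every increasing family $\mathcal V$, Strassen's theorem [S] gives a coupling of $\omega\sim\mathbb P_{1-p}$ and $\omega'\sim\mathbb P'_{1-p}$ in which $\mathcal A(\omega)\subset\mathcal A(\omega')$ except with probability $CL^{C\alpha-c}$. Also apply Lemma 11 to $\omega$, with $a=\rho$ and $b=L^{1-\alpha}/10$. For small $\alpha$, the total failure probability is at most $L^{-\alpha}$.

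Let $u,v\in B(N)$ be connected in $\omega$. If $|u-v|\le5b$, take $u'=v'$ nearest to $u$. Otherwise their anchors give a pair $(z_u,z_v)\in\mathcal A(\omega)\subset\mathcal A(\omega')$. So a single $\omega'$-cluster comes within $b+3\rho+1\le L^{1-\alpha}$ of both $u$ and $v$. ∎

## 6. The time constant

Work under $\mathbb P_{1-p}$. Put $X=L^\varepsilon$ and $D=X^{1/20}$, where $\varepsilon>0$ is a small constant fixed in Lemma 14. Let $G$ be the event that:

* $T(u,v)\le D$ for all $u,v\in\Lambda_{L^2}$ with $|u-v|\le3L$;
* every open cluster meeting $\Lambda_{L^2}$ has diameter at most $DL$.

Such $u,v$ can be joined using $O(1)$ edges and lengthwise crossings of $O(\log L)$ rectangles of aspect ratio 2 and size $O(L)$. If crossing one of these rectangles costs at least $j$, it has $j$ edge-disjoint dual crossings in the other direction. By BK and RSW, this has probability at most $e^{-cj}$. Together with (F4), this gives $\mathbb P(G^c)\le\exp(-X^{1/30})$.

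Let $|x|\le2XL$. On $G$,
$$|x|/(DL+1)-1\le T(0,x)\le CXD.\tag{12}$$
A geodesic from $0$ to $x$ meets at most $T(0,x)+1$ clusters. So on $G$ it stays in $B(X^2L)$ and meets at most $CXD^3$ squares of the grid $L\mathbb Z^2$. Let $M(x)$ be a median of $T(0,x)$.

**Lemma 13.** For $|x|\le2XL$,
$$\mathbb P\big(|T(0,x)-M(x)|\ge X^{3/4}\big)\le\exp(-X^{1/40}).$$

*Proof.* Group the edges of $\Lambda_{L^2}$ into independent blocks according to these squares, and put all other edges in one further block. Let $\omega,\tilde\omega\in G$, and suppose that they differ in $j$ of the blocks used by an $\omega$-geodesic. Follow this geodesic. On entering such a block, jump to its last visit there, at $\tilde\omega$-cost at most $D$. This shows $T_{\tilde\omega}(0,x)\le T_\omega(0,x)+jD$.

So every point of $G\cap\{T(0,x)\le y\}$ has convex distance at least
$$\frac{X^{3/4}}{D\sqrt{CXD^3}}=cX^{1/8}$$
from $G\cap\{T(0,x)\ge y+X^{3/4}\}$. Talagrand's inequality [T, Theorem 4.1.1] states that $\mathbb P(A)\,\mathbb P(d(\cdot,A)\ge t)\le e^{-t^2/4}$ for the convex distance $d$. Hence the product of the probabilities of these two sets is at most $\exp(-cX^{1/4})$. Take $y=M(x)$ and $y=M(x)-X^{3/4}$. ∎

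The next lemma shows that short jumps of unit cost give almost no advantage.

**Lemma 14.** If $\varepsilon$ is small enough, the following holds with probability $1-o(1)$, uniformly in $|x|\le2XL$. Suppose that $\mathcal C_0,\dots,\mathcal C_k$ are open clusters and that $u_i,v_i\in\mathcal C_i\cap B(2X^2L)$ satisfy
$$|u_0|,\ |v_{i-1}-u_i|,\ |v_k-x|\le3L^{1-\alpha}.$$
Then $T(0,x)\le k+3D$.

*Proof.* Let $K$ and $h$ be large constants, and put $\ell_j=LX^{-h^j}$ for $0\le j\le K$. With probability $1-o(1)$, the following hold around every vertex of $B(3X^2L)$.

**(a)** There are at most $K$ edge-disjoint dual arms from radius $4K\ell_0$ to radius $L/4$. By BK, (F1) and a union bound, this fails with probability at most $C_KX^{6-cK}$.

**(b)** For $1\le j\le K$, the event $E(4K\ell_j,\ell_{j-1}/4)$ does not occur. By Lemma 4, this fails with probability at most
$$C_K\sum_j(X^2L/\ell_j)^2(\ell_j/\ell_{j-1})^{2+c}=C_K\sum_jX^{4+(2-c(h-1))h^{j-1}}.$$

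Fix $K$ and $h$ so that both bounds tend to zero. Then fix $\varepsilon<\alpha h^{-K}$. In particular $\ell_K\ge3L^{1-\alpha}$ and $X^2\le L^\alpha$. Assume (a), (b) and $G$.

The boundaries of the sets $\{v:T(0,v)<i\}$, for $1\le i\le T(0,x)$, contain $T(0,x)$ edge-disjoint dual circuits separating $0$ from $x$. On $G$, at most $2D$ of them have diameter less than $L$. Discard those, and let $\tau(v)$ be the number of remaining circuits that separate $v$ from $0$. Then:

* $\tau(0)=0$ and $\tau(x)\ge T(0,x)-2D$;
* $\tau$ is constant on clusters and changes by at most 1 along an edge;
* by (a), $\tau$ differs by at most $K$ between vertices of $B(3X^2L)$ within distance $4K\ell_0$.

Write $\tau_i$ for the value of $\tau$ on $\mathcal C_i$. Call $i$ *big* if $\operatorname{diam}\mathcal C_i\ge\ell_0$.

Suppose that no index strictly between $i$ and $i'$ is big. If $i'-i\le2K$, then $|v_i-u_{i'}|\le4K\ell_0$, so $|\tau_i-\tau_{i'}|\le K$. Cutting longer intervals into pieces of length between $K$ and $2K$, we get in all cases
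$$|\tau_i-\tau_{i'}|\le\max(K,i'-i).\tag{13}$$

Now let $i<i'$ be consecutive big indices with $i'-i<K$. One of the $K$ intervals $[\ell_j,\ell_{j-1})$ contains the diameter of no intermediate cluster. Among $\mathcal C_i,\dots,\mathcal C_{i'}$, keep those of diameter at least $\ell_{j-1}$. These include the first and the last. Successive kept clusters are within $2K\ell_j$ of each other, so by (b) they are equal or adjacent. Hence $|\tau_i-\tau_{i'}|\le i'-i$.

By (13), this last inequality holds for all consecutive big indices. Applying (13) also to the initial and final stretches gives $|\tau_k-\tau_0|\le k+2K$. So $\tau(x)\le k+4K$, and $T(0,x)\le k+4K+2D\le k+3D$. ∎

**Proposition 15.** For unit vectors $u,v$, we have $\mu_p(u)/\mu_p(v)\le1+CX^{-1/80}$.

*Proof.* Put $N=XL$ and $\mathcal S=\{x\in\mathbb Z^2:N\le|x|<N+1\}$. Given $x,x'\in\mathcal S$, choose $\theta$ with $|e^{i\theta}x'-x|\le1$, and use the coupling of Theorem 2.

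An $\omega$-geodesic from $0$ to $x$ consists of $T_\omega(0,x)+1$ open paths, possibly trivial, separated by single edges. On $G$ it lies in $B(L^{1+\alpha})$. Theorem 2 turns these paths into a chain of $\omega'$-clusters as in Lemma 14. So with probability $1-o(1)$,
$$T_{\omega'}(0,e^{i\theta}x')\le T_\omega(0,x)+3D.$$
By Lemma 13, $M(x')\le M(x)+3X^{3/4}$.

Let $M=\min_{x\in\mathcal S}M(x)$. By (12), $M\ge X^{19/20}/2$.

For a unit vector $u$, take $x\in\mathcal S$ within bounded distance of $Nu$. Subadditivity, Lemma 13 and the bound $T(0,x)\le2|x|$ give
$$N\mu_p(u)\le\mathbb ET(0,x)+C\le M+CX^{3/4}.$$

For the lower bound we use the block argument of Grimmett and Kesten [GK]. Cut a self-avoiding path from $0$ into pieces, each ending when it first reaches distance $N$ from its start. The displacement of each complete piece lies in $\mathcal S$. A path that reaches distance $k(N+1)$ has at least $k$ complete pieces.

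Call a piece *fast* if its cost is at most $M-X^{3/4}$. By BK and Lemma 13, the probability that some path has at least $kX^{-1/80}$ fast pieces among its first $k$ is at most
$$(2|\mathcal S|)^k\exp(-kX^{1/80}).$$
For large $L$ this tends to zero as $k\to\infty$. Therefore
$$(N+1)\mu_p(u)\ge(1-X^{-1/80})(M-X^{3/4}).$$
The two bounds prove the proposition. ∎

## 7. Proofs of Theorem 1 and Corollary 3

We recall the definition of $\beta_p$ from [BLPR, §2.1]. At an interior vertex $x_i$ of a path, the *right-boundary edges* are the oriented edges leaving $x_i$ that lie strictly between $x_ix_{i-1}$ and $x_ix_{i+1}$ in counterclockwise order. A path is *right-most* if it uses each oriented edge at most once and uses none of its right-boundary edges.

Let $b(x,y)$ be the least number of open right-boundary edges of an open right-most path from $x$ to $y$. Write $[x]$ for the vertex of the infinite cluster nearest to $x$. Under $\mathbb P_p$, the limit $\beta_p(x)=\lim b([0],[nx])/n$ exists and is a norm [BLPR, Theorem 2.1]. The concentration estimate [BLPR, Theorem 3.1] states that
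$$\mathbb P_p\left(\left|\frac{b([x],[y])}{\beta_p(y-x)}-1\right|>\delta\right)\le C_{p,\delta}\exp\big(-c_{p,\delta}\log^2|y-x|\big).\tag{14}$$

*Proof of Theorem 1.* We first prove $\beta_p=\mu_p$, the bond analogue of Yao's observation in [Y1]. This part holds for every $p>1/2$. Sample $\omega\sim\mathbb P_p$ and give each dual edge $e^*$ the cost $\omega(e)$. This first-passage model has time constant $\mu_p$.

Listed in order, the duals of the right-boundary edges of a path form a walk between faces next to its two endpoints. Hence $\mu_p\le\beta_p$.

Conversely, fix $x\in\mathbb Z^2\setminus\{0\}$ and put $o=(\frac12,\frac12)$. Let $\Gamma$ be a geodesic of the dual lattice from $o$ to $o+nx$, with cost $T_n$. Close the edges crossed by $\Gamma$. Almost surely the infinite cluster has circuits around every box, so $\Gamma$ lies in a bounded face of the modified infinite cluster.

Walk around the boundary of this face, keeping the face on the right. This is an open right-most circuit whose right-boundary edges are closed in the modified configuration. Each oriented edge occurs at most once among them. So at most $2T_n$ of them are open in $\omega$.

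The circuit surrounds $\Gamma$. It therefore has vertices $y$ and $y'$ within distance 1 of the rays $o-\mathbb R_+x$ and $o+nx+\mathbb R_+x$, respectively. Splitting it at these vertices gives
$$b(y,y')+b(y',y)\le2T_n.$$
There are $O(k^2)$ possible pairs $(y,y')$ with $|y-y'|\le k$. By (14) and a union bound, with probability tending to one both terms on the left are at least $(1-\delta)(n\beta_p(x)-O(1))$. Thus $\beta_p(x)\le\mu_p(x)$, and the two norms agree.

By Proposition 15 and (1),
$$\delta_p:=\sup_{|u|=1}\left|\frac{\beta_p(u)}{\beta_p(1)}-1\right|\le CL^{-\varepsilon/80}\le C(p-\tfrac12)^{\varepsilon/160}.$$
It follows that
$$B\big((1-\delta_p)\mu_p(1)\big)\subset W_p\subset B\big((1+\delta_p)\mu_p(1)\big).$$
Normalizing the area gives $d_H(\widehat W_p,B(1/\sqrt\pi))\le C\delta_p$.

The ratio of the $\beta_p$-length of a rectifiable curve to its Euclidean length lies between $(1-\delta_p)\mu_p(1)$ and $(1+\delta_p)\mu_p(1)$. The Euclidean isoperimetric theorem then gives $|\varphi_p/(2\sqrt\pi\mu_p(1))-1|\le\delta_p$. Reducing the exponent absorbs the constants. ∎

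*Proof of Corollary 3.* Put $Y=\varepsilon'\log L$ and $N=YL$. By (F4), we can fix $\varepsilon'>0$ so that $e^{-N\chi(v)}\ge L^{-\alpha}$ for all unit vectors $v$. Let
$$f_j(x)=\mathbb P_{1-p}\big(B(0,jL)\leftrightarrow B(x,jL)\big).$$
Let $x'$ be the vertex nearest to $Nv$. Glue translates of the event defining $f_3(x')$ with open circuits, using FKG and RSW. This gives $f_3(x')\le Ce^{-N\chi(v)}$. So by Theorem 2, every vertex $x$ within distance 1 of $\partial B(N)$ satisfies
$$f_2(x)\le f_3(x')+L^{-\alpha}\le Ce^{-N\chi(v)}.$$

Choose a set $S$ of at most $CY$ such vertices that forms an $L$-net of $\partial B(N)$. Follow a long self-avoiding open path from $y_0=0$. When it next leaves $B(y_i,N)$, choose $y_{i+1}\in y_i+S$ within $2L$ of the exit vertex. Successive pieces are edge-disjoint connections from $B(y_i,2L)$ to $B(y_{i+1},2L)$. By BK, for every unit vector $u$,
$$e^{-(N+1)\chi(u)}\le\sum_{x\in S}f_2(x)\le CYe^{-N\chi(v)}.$$
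Since $N\chi(u)\asymp Y$, we obtain $\chi(v)/\chi(u)\le1+C\log Y/Y$. ∎
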